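\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}

\title{Ryser's Minimum Permanent Conjecture in Large Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Ryser's conjecture on minimum permanents in all sufficiently large
orders. Suppose that the $n\times n$ zero--one matrices with $k$ ones in each
row and column include the incidence matrix $D$ of a symmetric design. Then
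every matrix $A$ of this class that is not a design satisfies
\[
\per A\ge\per D\cdot
\exp\!\left(\Bigl(\frac14-o(1)\Bigr)\frac{\|AA\tp-DD\tp\|_F^2}{k^4}\right)
>\per D .
\]
For all sufficiently large $n$ and every $k$, we also prove Minc's conjecture
that the minimum of $\per(A/k)$ decreases with $k$.
\end{abstract}

\section{Introduction and main results}

For $1\le k\le n$ and $n\ge2$, let $\Lambda_n^k$ be the set of $n\times n$
zero--one matrices with $k$ ones in every row and column. The
\emph{permanent}
\[
\per A=\sum_{\pi\in S_n}\prod_{i=1}^n a_{i,\pi(i)}
\]
of $A\in\Lambda_n^k$ counts the perfect matchings of a $k$-regular bipartite
graph. Let $\one$ be the all-ones vector and put $\lambda=k(k-1)/(n-1)$. We
call $A$ a \emph{design} if $AA\tp=(k-\lambda)I+\lambda\one\one\tp$, that
is, if $A$ is the incidence matrix of a symmetric $(n,k,\lambda)$ design.
Projective planes and Hadamard designs are examples. We measure the failure
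of this equation in the Frobenius norm, by
\begin{equation}\label{eq:defect}
\Delta=\Delta(A)=k^{-4}\,\|AA\tp-(k-\lambda)I-\lambda\one\one\tp\|_F^2 .
\end{equation}

Ryser conjectured that whenever $\Lambda_n^k$ contains designs, one of them
minimizes the permanent on $\Lambda_n^k$. Minc conjectured that
\[
P(n,k)=\min\{\per(A/k):A\in\Lambda_n^k\}
\]
decreases with $k$. These are Conjectures~5 and~6 of Minc's
list~\cite[Section~8.4]{minc}. Both were open in the survey of Cheon and
Wanless~\cite{cw}, which reports a computer verification of Ryser's
conjecture in small orders. We know of no earlier proof of it for an infinite
family of nontrivial parameters. Wanless~\cite{wanless6} proved Minc's
conjecture for matrices that are sufficiently small, sparse or dense. The
lower bounds of Schrijver~\cite{schrijver} and Gurvits~\cite{gurvits} give the
correct exponential order of $P(n,k)$~\cite{wanlessadd}, but they do not
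distinguish between members of $\Lambda_n^k$. Csikv\'ari~\cite{csikvari}
showed that short cycles improve Schrijver's bound in vertex-transitive
graphs. Asymptotic formulas for the permanent were found by Godsil and
McKay~\cite{gm} for $k$ close to $n$, and by McCullagh~\cite{mccullagh} for
dense matrices with a spectral gap; see~\cite{li,dw} for recent versions.

\begin{theorem}\label{thm:ryser}
For every $\eta\in(0,1/4)$ there is an $n_0$ with the following property. If
$n\ge n_0$, if $D\in\Lambda_n^k$ is a design, and if $A\in\Lambda_n^k$ is not
a design, then
\begin{equation}\label{eq:gap}
\per A\ge e^{(1/4-\eta)\Delta(A)}\per D>\per D .
\end{equation}
In particular, every minimizer of the permanent on $\Lambda_n^k$ is then a
design.
\end{theorem}

\begin{theorem}\label{thm:minc}
For all sufficiently large $n$, we have $P(n,1)>P(n,2)>\dots>P(n,n)$.
\end{theorem}

Neither theorem restricts $k$, so each conjecture is left open for only
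finitely many pairs $(n,k)$. We do not treat those pairs, and we have not
computed the thresholds. The quantity $k^4\Delta(A)/4$ in~\eqref{eq:gap} is
the number of $4$-cycles in the graph of $A$ minus the number in the graph of
$D$.

Both proofs set a lower bound valid on all of $\Lambda_n^k$ against an
expansion about $J=\one\one\tp/n$. Write $\|\cdot\|$ for the operator norm,
and define
\begin{equation}\label{eq:notation}
\begin{gathered}
X=\frac Ak-J,\qquad \rho=\|X\|_F^2=\frac nk-1,\qquad
\gamma_n=\frac{n!}{n^n},\qquad L(A)=\log\frac{\per(A/k)}{\gamma_n},\\
\varepsilon=n^{-1/100},\qquad
\Phi(n,k)=\frac\rho2-\frac{\rho(\rho+2)}{12n}
=\frac n{2k}-\frac n{12k^2}-\frac12+\frac1{12n}.
\end{gathered}
\end{equation}
Throughout, $n$ is large, and asymptotic estimates are uniform in $k$ and $A$.

\begin{theorem}\label{thm:bounds}
Let $k\ge\sqrt n/\log^2n$ and $A\in\Lambda_n^k$. Then
\begin{equation}\label{eq:global}
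L(A)\ge\Phi(n,k)+\frac\Delta4-O\bigl(n^{-1/20}(\Delta+\log^4n)\bigr).
\end{equation}
If $\|X\|\le\varepsilon$, then
\begin{equation}\label{eq:local}
L(A)=\Phi(n,k)+\frac\Delta4
+O\bigl((\|X\|+n^{-1/5})(\Delta+n/k^2)\bigr).
\end{equation}
If $\|X\|\le\varepsilon$, $A$ is not a design, and $D\in\Lambda_n^k$ is a
design, then
\begin{equation}\label{eq:relative}
L(A)-L(D)=\bigl(\tfrac14+o(1)\bigr)\Delta .
\end{equation}
\end{theorem}

The plan is taken from Lavi's proofs of the Wang and Marcus--Minc transform
inequalities~\cite{laviwang,lavimm}. He bounds one permanent from below by a
stability form of the van der Waerden inequality, bounds another from above by
the centered expansion, and compares the coefficients of a common squared
Frobenius norm. His norm $\|X\|_F$ is constant on $\Lambda_n^k$, so we carry
out the plan at the next order, where $\Delta$ takes its place. This requires
new estimates on both sides. Section~2 collects the tools, Section~3
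proves~\eqref{eq:global}, and Section~4 proves~\eqref{eq:local}. Section~5
proves~\eqref{eq:relative} and deduces Theorems~\ref{thm:ryser}
and~\ref{thm:minc}.

\section{Input estimates}

Put $s=\rho/(n-1)\le1/k$ and
\begin{equation}\label{eq:E}
E=XX\tp-s(I-J),\qquad E'=X\tp X-s(I-J).
\end{equation}
Then $k^2s=k-\lambda$, the matrix $k^2E$ is the one inside the norm
in~\eqref{eq:defect}, and $k^2E'$ is its analogue for $A\tp$. Hence $E$ and
$E'$ have zero diagonal, and
\begin{equation}\label{eq:trace}
\Delta=\|E\|_F^2=\|E'\|_F^2=\tr(XX\tp)^2-\frac{\rho^2}{n-1}.
\end{equation}
Each of $X,E,E'$ has zero line sums, entries at most $1/k$ in absolute value,
and absolute line sums at most $2$. Every line of $X$ has squared length
$\rho/n\le1/k$.

Let $\sigma_j(X)$ be the sum of the permanents of all $j\times j$ submatrices
of $X$, with $\sigma_0=1$. The \emph{centered
expansion}~\cite[equation~(4.1)]{lavimm} is
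\begin{equation}\label{eq:centered}
\per(J+X)=\sum_{j=0}^n\frac{(n-j)!}{n^{n-j}}\sigma_j(X).
\end{equation}
Put $g_k=(1-1/k)^{k-1}$, with $g_1=1$. Schrijver~\cite{schrijver} and
Wanless~\cite{wanlessadd} proved, respectively,
\begin{equation}\label{eq:schrijver}
P(n,k)\ge g_k^{\,n},\qquad
\lim_{n\to\infty}P(n,k)^{1/n}=g_k\quad\text{for fixed }k .
\end{equation}
We also use Gaussian concentration for Lipschitz functions, and the
Maurey--Pisier inequality~\cite{pisier}: if $g$ is a standard Gaussian vector
and $H$ is a real $C^1$ function whose gradient grows at most linearly, then
\begin{equation}\label{eq:pisier}
\Ex\exp\bigl(H(g)-\Ex H(g)\bigr)\le\Ex\exp\bigl(\pi^2|\nabla H(g)|^2/8\bigr).
\end{equation}

The remaining inputs concern random matchings. Let $G$ be a bipartite graph
with positive edge weights $\omega_e$, and give each set of edges the product
of its weights. Let $Z$ be the total weight of all matchings, and let $Z_S$ be
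the same sum for $G$ with the vertex set $S$ deleted. Choose a matching with
probability proportional to its weight. A vertex $v$ is \emph{free} if it is
not covered; this has probability $u_v=Z_v/Z$. Define
\[
T_{ab}=T^G_{ab}=\sum_{\gamma}\omega(\gamma)\,(Z_\gamma/Z)^2,
\]
where $\gamma$ runs over the paths from $a$ to $b$. In particular,
$T_{aa}=u_a^2$.

\begin{lemma}[Heilmann--Lieb~\cite{hl}]\label{lem:hl}
For $a\ne b$, we have
$ZZ_{ab}-Z_aZ_b=\pm\sum_\gamma\omega(\gamma)Z_\gamma^2$, with the plus sign
when $a,b$ lie on opposite sides and the minus sign otherwise. This remains
true if each free vertex $v$ contributes a factor $z_v$ to the weight of a
matching. With these factors, $Z\ne0$ whenever all $z_v$ have positive real
part.
\end{lemma}

Thus $\pm T_{ab}$ is the covariance of the events that $a$ and $b$ are free.

\begin{lemma}\label{lem:T}
\textup{(i)} $\sum_bT_{ab}=u_a$ for every $a$.
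\textup{(ii)} The restriction of $T$ to either side of $G$ is positive
semidefinite.
\textup{(iii)} For distinct vertices $a,b,v$,
\[
\Bigl|\sqrt{T^{G-v}_{ab}}-\sqrt{T_{ab}}\Bigr|\le\sqrt{T_{av}T_{vb}}\,/u_v .
\]
\end{lemma}

\begin{proof}
The numbers of free vertices on the two sides differ by a constant. Taking the
covariance of this difference with the event that $a$ is free gives
$\sum_{b\ne a}T_{ab}=u_a(1-u_a)$, which is (i).

Multiplying the $z_v$ by $\mathrm i$ on one side and by $-\mathrm i$ on the
other multiplies $Z$ by a nonzero constant. So $Z\ne0$ when the variables of
the first side lie in the upper half-plane and those of the second side lie in
the lower one. Let the latter tend to $1$. By Hurwitz's theorem we obtain a
real stable polynomial with nonnegative coefficients. Its homogenization is
stable~\cite[Theorem~4.5]{bbl}, so it is log-concave on the positive
orthant~\cite{bh}. The Hessian of its logarithm at $\one$ is the restriction
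of $-T$. This proves (ii).

Let $\chi$ be the indicator that $v$ is free, and reweight the matchings by
$1+t(\chi-u_v)$ for real $t$. This factor has mean one. The reweighted
covariance of the events that $a$ and $b$ are free is $\pm f(t)$, where
\[
f(t)=T_{ab}+ct+T_{av}T_{vb}\,t^2
\]
for some real $c$. Here we used that the three signs attached to $ab,av,vb$
have product $-1$. For $t\ne1/u_v$, the reweighting amounts to a real factor
$z_v$ and a rescaling, so $f(t)\ge0$ by Lemma~\ref{lem:hl}. Hence
$|c|\le2\sqrt{T_{ab}T_{av}T_{vb}}$. Since $f(1/u_v)=T^{G-v}_{ab}$, (iii)
follows.
\end{proof}

\section{The global lower bound}

We tilt the random matching so that all vertices are free with the same
probability $u$, and then integrate over $u$. The tilt is a capacity
optimization in the sense of Gurvits~\cite{gurvits}. It replaces the symmetry
in Csikv\'ari's use of Lemma~\ref{lem:hl} for vertex-transitive
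graphs~\cite{csikvari}.

\subsection{Balanced weights}

Let $G$ be the bipartite graph of $A$. For $h\in\mathbb R^{2n}$, put
\[
\Psi(h)=\sum_{\mathcal M}k^{-|\mathcal M|}
\exp\Bigl(\sum_{v\text{ free}}h_v\Bigr),\qquad
F(u)=\inf_h\Bigl(\log\Psi(h)-u\sum_vh_v\Bigr),
\]
where $\mathcal M$ runs over all matchings. The terms of $\Psi(h)$ define the
random matching with edge weights $\omega_{vw}=e^{-h_v-h_w}/k$. The function
$F$ is finite, concave and upper semicontinuous on $[0,1]$, hence continuous.
Also $F(0)=\log\per(A/k)$ and $F(1)=0$.

The convex hull $\mathcal P$ of the indicator vectors of the free sets contains
$0$ and $\one$, and is an affine image of the matching polytope. Let $0<u<1$
and write $\theta=1-u$. The point $u\one$ is the image of the interior point
whose edge coordinates all equal $\theta/k$, so it lies in the relative
interior of $\mathcal P$. Consequently $\log\Psi(h)-u\sum h_v$ is coercive, with
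positive definite Hessian, on the linear span of $\mathcal P$, and it is
constant in the orthogonal directions. Its minimizer $h(u)$ in that span is
smooth in $u$. Under the corresponding \emph{balanced weights}, every vertex is
free with probability $u$. The function
\[
y(u)=\frac1n\sum_vh_v(u)=-\frac{F'(u)}n
\]
has positive derivative.

For real $y$, let $\varphi(y)$ be the minimum of $\Psi$ on the hyperplane
$\sum h_v=ny$. It is attained, by coercivity, and the Lagrange condition says
that the minimizing weights are balanced. Thus $y(u)$ maps $(0,1)$ onto
$\mathbb R$, the function $\varphi$ is smooth, and $\varphi'=nu\varphi$ at
$y=y(u)$.

\subsection{Few free vertices}

\begin{lemma}\label{lem:bessel}
For all real $y$, we have
$\varphi(y)\le\per(A/k)\sum_{j\ge0}(n^2e^y)^j/j!^2$.
\end{lemma}

\begin{proof}
Use the balanced weights for $y$, with $\omega=0$ on nonedges. Fix distinct
columns $j,l$. For vectors $a,b$ indexed by the rows, put
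\[
f(a)=\sum_ia_iZ_{ijl},\qquad
\langle a,b\rangle=\sum_{i\ne i'}a_ib_{i'}Z_{ii'jl}.
\]
Take $a_i=\omega_{ij}$ and $b_i=\omega_{il}$. Since
$Z_{jl}+f(a)=Z_l=Z_j=Z_{jl}+f(b)$, we have $f(a-b)=0$.
Lemma~\ref{lem:T}(ii) for $G-j-l$ therefore gives
$\langle a-b,a-b\rangle\le0$. It follows that
\[
\sum_i(\omega_{ij}Z_{il}+\omega_{il}Z_{ij})
=2f(a)+\langle a,a\rangle+\langle b,b\rangle
\le2f(a)+2\langle a,b\rangle=2(Z-Z_j)\le2Z .
\]
Also $\sum_i\omega_{ij}Z_{ij}\le Z$. Summing over the columns, we obtain
\[
\sum_iW_ir_i\le n^2,\qquad\text{where }\
W_i=\sum_l\omega_{il},\quad r_i=\sum_jZ_{ij}/Z .
\]
By regularity and the arithmetic--geometric mean inequality,
$\prod_iW_i\ge e^{-ny}$. So the geometric mean of the $r_i$, and hence their
harmonic mean, is at most $ne^y$.

Let $c$ be supported on the rows, with $c_i$ proportional to $1/r_i$ and
$\sum c_i=n$. Then $\varphi(y+t)\le\Psi(h+tc)$, with equality at $t=0$. There
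are as many free rows as free columns, so Cauchy--Schwarz gives
\[
\frac{\varphi''(y)}{\varphi(y)}
\le\Ex\Bigl(\sum_{i\text{ free}}c_i\Bigr)^2
\le\sum_ic_i^2r_i=\frac{n^2}{\sum_i1/r_i}\le n^2e^y .
\]
The series $\beta(y)$ in the statement satisfies $\beta''=n^2e^y\beta$. Hence
$\varphi'\beta-\varphi\beta'$ is nonincreasing. As $y\to-\infty$, we have
$\varphi\to\per(A/k)$ and $\varphi'\to0$, so this Wronskian tends to zero.
Therefore $\varphi/\beta$ is nonincreasing, which proves the lemma.
\end{proof}

\subsection{The gain from cycles}

Fix the balanced weights for $u$. Let $C$, $C^v$ and $C^{vw}$ be $u^{-2}$ times
the matrices $T$ of $G$, $G-v$ and $G-v-w$. Then $C$ has unit diagonal and row
sums $1/u$. By Lemma~\ref{lem:hl}, $C_{ab}\le1$ when $a,b$ lie on the same
side. Removing the first edge of a path gives
\begin{equation}\label{eq:firststep}
C_{vw}=\sum_{a\sim v}u^2\omega_{va}C^v_{aw}\qquad(v\ne w).
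\end{equation}
For an edge $e=vw$, we have $Z_{vw}/Z=u^2(1+C_e)$, so $e$ lies in the matching
with probability $\mu_e=u^2\omega_e(1+C_e)$. The term $a=w$
of~\eqref{eq:firststep} is $(1+C_e)\mu_e$. Write the sum of the other terms as
$(1+C_e)d_e$. Removing the last edge of each path as well, we get
\begin{equation}\label{eq:d}
(1+C_e)d_e=\sum_{a\ne w}u^2\omega_{va}C^v_{aw}
=(1+C_e)^2\sum_{a\ne w,\ b\ne v}u^2\omega_{va}\,u^2\omega_{wb}\,C^{vw}_{ab}.
\end{equation}
Since $C_e=(1+C_e)(\mu_e+d_e)$,
\begin{equation}\label{eq:edge}
\frac1{1+C_e}=1-\mu_e-d_e,\qquad u^2\omega_e=\mu_e(1-\mu_e-d_e).
\end{equation}
Put $\psi(x)=x-1-\log x\ge0$ and
\[
\Gamma(u)=\frac1k\sum_e\bigl(\psi(k\mu_e/\theta)+d_e\bigr)\ge0 .
\]
Take logarithms in the second identity of~\eqref{eq:edge}, bound
$\log(1-\mu_e-d_e)$ by the tangent to the logarithm at $1-\theta/k$, and sum
over the $nk$ edges. As $\sum\mu_e=n\theta$ and $\sum\log(k\omega_e)=kF'(u)$,
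the result is
\begin{equation}\label{eq:derivative}
-F'(u)\ge n\log\frac{u^2}{\theta(1-\theta/k)}+\Gamma(u).
\end{equation}
The first term on the right has integral $n\log g_k$ over $(0,1)$, which is
Schrijver's bound. To estimate the second, put
\[
\delta=n^{-1/10},\qquad u_0=n^{-7/10},\qquad q=k^{-4}\tr(AA\tp)^2\ge n/k^2 .
\]

\begin{lemma}\label{lem:gain}
If $k\ge\sqrt n/\log^2n$ and $u_0\le u<1$, then
\[
\Gamma(u)\ge\theta^3\Bigl(q-\frac{2n}{k^2}\Bigr)+\frac{\theta^5}{1-\theta^2}
-O\bigl(\sqrt\delta\,(q+1/u)\bigr).
\]
\end{lemma}

\begin{proof}
Put $K=q+1/u$. The two main terms add up to at most $\theta^3K$, so we may
assume that $\Gamma\le K$ and $\theta\ge\sqrt\delta$. Note that
$\delta^3k\ge1$ and $\delta^3nu\ge1$. We will use that, for $x,y,z\ge0$,
\begin{equation}\label{eq:square}
\sqrt x\ge\sqrt y-\sqrt z\quad\text{implies}\quad x\ge(1-\delta)y-z/\delta .
\end{equation}

\emph{Step 1: an entrywise inequality.} Call an edge \emph{good} if
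$|k\mu_e/\theta-1|\le\delta$ and $d_e\le\delta^2$. Since $\Gamma\le K$, only
$O(kK/\delta^2)$ edges are not good. By~\eqref{eq:edge}, a good edge satisfies
\begin{equation}\label{eq:good}
C_e\le(1+2\delta)(\theta/k+d_e)=O(\delta^2),\qquad
u^2\omega_e\ge(1-2\delta)\theta/k .
\end{equation}
Let $B$ be the $2n\times2n$ adjacency matrix of $G$ divided by $k$, and let
$B_0$ be its restriction to the good edges. If $va$ is good and $w\ne v$, then
\[
C^v_{aw}\ge(1-\delta)C_{aw}-O(\delta)C_{vw}.
\]
For $a\ne w$ this follows from Lemma~\ref{lem:T}(iii) and~\eqref{eq:square},
and for $a=w$ the left side is at least $1$. Insert this
in~\eqref{eq:firststep}. For a suitable absolute constant $c\ge2$, the matrix
$M=(1-c\delta)\theta B_0$ then satisfies $C_{vw}\ge(MC)_{vw}$ for all $v\ne w$.
Thus
\begin{equation}\label{eq:entrywise}
C\ge I+MC-R\qquad\text{entrywise},
\end{equation}
where $R$ is the diagonal part of $MC$. From~\eqref{eq:good} we get
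$M_{va}\le u^2\omega_{va}$ and
\begin{equation}\label{eq:R}
R_{vv}=O(\delta^2),\qquad
\frac{\tr R}k\le\frac{2\theta^2n}{k^2}+O(\delta K),\qquad
\sum_vR_{vv}^2\le\sum_{v,a}M_{va}C_{va}^2=O(K).
\end{equation}

\emph{Step 2: paths of length three.} Let $\sum^*$ denote summation over the
ordered paths $a,v,w,b$, with weight $M_{av}M_{vw}M_{wb}$. The two identities
in~\eqref{eq:d} give
\[
\sum\nolimits^*C^v_{aw}=O(K),\qquad
\sum\nolimits^*C^{vw}_{ab}\le\sum_{v,w}M_{vw}d_{vw}\le2\theta\Gamma .
\]
Lemma~\ref{lem:T}(iii) gives $C_{aw}\le2C^v_{aw}+2C_{av}C_{vw}$. By symmetry
and~\eqref{eq:R}, it follows that $\sum^*C_{vb}=\sum^*C_{aw}=O(K)$.

In $G-v$, the vertex $w$ is free with probability at least $u$. Two
applications of Lemma~\ref{lem:T}(iii) therefore give
\[
\sqrt{C^{vw}_{ab}}\ge\sqrt{C_{ab}}-\sqrt{C_{av}C_{vb}}
-\sqrt{C^v_{aw}C^v_{wb}}.
\]
On a path of good edges, $C_{av}=O(\delta^2)$ and
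$C^v_{wb}\le2C_{wb}+2C_{wv}C_{vb}=O(\delta^2)$. Hence
$C^{vw}_{ab}\ge(1-\delta)C_{ab}-O(\delta)(C_{vb}+C^v_{aw})$, and
\begin{equation}\label{eq:paths}
2\theta\Gamma\ge(1-\delta)\sum\nolimits^*C_{ab}-O(\delta K).
\end{equation}
The walks with $a=w$ or $b=v$ contribute at most $2\sum_v(M^2)_{vv}R_{vv}$ to
$\tr(M^3C)$, and $(M^2)_{vv}\le\theta^2/k$. By~\eqref{eq:R},
\begin{equation}\label{eq:backtrack}
\sum\nolimits^*C_{ab}\ge\tr(M^3C)-\frac{4\theta^4n}{k^2}-O(\delta K).
\end{equation}
Odd powers of $M$ have zero diagonal, so three uses of~\eqref{eq:entrywise}
give
\begin{equation}\label{eq:three}
\tr(M^3C)\ge\tr(M^4C)\ge(1-O(\delta^2))\tr M^4+\tr(M^6C).
\end{equation}

\emph{Step 3: the two traces.} We have $\tr B^4=2q$, and the entries of $B^3$
are at most $1/k$. Hence
$\tr B^4-\tr B_0^4\le4\tr((B-B_0)B^3)=O(K/(\delta^2k))$, and
\begin{equation}\label{eq:M4}
\tr M^4\ge2\theta^4q-O(\delta K).
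\end{equation}
Let $\beta$ be the sum of the entries of the nonnegative matrix $\theta B-M$.
Then $\beta=O(\delta n+K/\delta^2)$, so $\beta/(nu)=O(\delta K)$. Let $C_0$
retain the entries of $C$ that join vertices of the same side, and put
$S=\one\tp C_0\one$. Summing~\eqref{eq:entrywise} over these positions gives
\[
S\ge2n+\theta(2n/u-S)-\beta/u-\tr R,
\qquad\text{so}\qquad
\frac Sn\ge\frac2{1-\theta^2}-O(\delta K).
\]
The vector $\xi=M^3\one$ satisfies $0\le\xi_v\le\theta^3$ and
$\sum_v(\theta^3-\xi_v)\le3\beta$. By Lemma~\ref{lem:T}(ii), the matrix
$M^3C_0M^3$ is positive semidefinite. Testing it on the normalized indicator
vectors of the two sides, we obtain
\begin{equation}\label{eq:M6}
\tr(M^6C)=\tr(M^3C_0M^3)\ge\frac{\xi\tp C_0\xi}n
\ge\frac{\theta^6S-6\beta/u}n
\ge\frac{2\theta^6}{1-\theta^2}-O(\delta K).
\end{equation}
Combine~\eqref{eq:paths}--\eqref{eq:M6} and divide by
$2\theta\ge2\sqrt\delta$.
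\end{proof}

\begin{proof}[Proof of~\eqref{eq:global}]
Put $m=nu_0=n^{3/10}$, and take $y=2\log u_0$ in Lemma~\ref{lem:bessel}. The
series there is the Bessel function
$I_0(2m)=e^{2m}(4\pi m)^{-1/2}(1+O(1/m))$. Since
$F(u_0)\le\log\varphi(y)-my$,
\[
F(0)-F(u_0)\ge2m\log u_0-2m+\tfrac12\log(4\pi m)-O(1/m).
\]
Up to $O(nu_0^2+m/k)=O(\delta)$, the expression $2m\log u_0-2m$ is the integral
over $(0,u_0)$ of the first term on the right of~\eqref{eq:derivative}. Now
integrate~\eqref{eq:derivative} over $(u_0,1)$, using Lemma~\ref{lem:gain} and
\[
\int_0^{1-u_0}\frac{\theta^5\,d\theta}{1-\theta^2}
=-\frac12\log(2u_0)-\frac34+O(u_0).
\]
Adding the two ranges gives
\[
\log\per(A/k)\ge n\log g_k+\frac12\log(2\pi n)-\frac34+\frac q4-\frac n{2k^2}
-O\bigl(n^{-1/20}(q+\log n)\bigr).
\]
Here $\log g_k=-1+1/(2k)+1/(6k^2)+O(k^{-3})$, and
$q=1+n/k^2+\Delta+O(1/k)$ by~\eqref{eq:trace}. Since $n/k^2\le\log^4n$,
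Stirling's formula yields~\eqref{eq:global}.
\end{proof}

\section{The centered expansion}

In this section $k\ge\sqrt n/\log^2n$ and $\|X\|\le\varepsilon$. Put
\[
p(z)=\sum_{j=0}^n\sigma_j(X)z^j,\qquad
\cX=\begin{pmatrix}0&X\\X\tp&0\end{pmatrix},\qquad
N=\lfloor kn^{-3/400}\rfloor .
\]
Let $\zeta$ be a positive random variable such that $n/\zeta$ has density
$x^ne^{-x}/n!$. Then $\Ex\zeta^j=n^j(n-j)!/n!$ for $j\le n$,
so~\eqref{eq:centered} reads
\begin{equation}\label{eq:gamma}
e^{L(A)}=\Ex\,p(\zeta).
\end{equation}
Godsil and McKay~\cite{gm} use a similar integral for rook polynomials.
Expansions over connected graphs like the one below appear
in~\cite{mccullagh,li}, and Gaussian representations of centered
subpermanents in~\cite{hnw,dw}. We need a version that allows $\rho$ to be as
large as $k$.

\subsection{Connected graphs}

Let $H$ be a bipartite multigraph whose two sides are designated as rows and
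columns. Let $t(H)$ be the sum, over all maps from its vertices to
$\{1,\dots,n\}$, of the product of the entries of $X$ along its edges. For
$\pi,\tau\in S_m$, let $H_{\pi,\tau}$ have the cycles of $\pi$ as row vertices
and the cycles of $\tau$ as column vertices. For each $a\le m$, it has one edge
joining the two cycles that contain $a$. The indicator that $i_1,\dots,i_m$
are distinct is $\det(1_{i_a=i_b})$. Expanding this determinant for both rows
and columns gives
$m!\,\sigma_m(X)=\sum_{\pi,\tau}\operatorname{sgn}(\pi\tau)\,t(H_{\pi,\tau})$.
By the exponential formula, $\log p(z)=\sum_m\ell_mz^m$ near $0$, where
\begin{equation}\label{eq:ell}
\ell_m=\frac1{m!}\sum_{H_{\pi,\tau}\text{ connected}}
\operatorname{sgn}(\pi\tau)\,t(H_{\pi,\tau}).
\end{equation}

Let $H$ be connected, with $m$ edges and $m-\kappa$ vertices. We call $\kappa$
its \emph{excess}. Summing along a spanning tree, and bounding each remaining
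edge by $1/k$, gives
\begin{equation}\label{eq:tree}
|t(H)|\le2^mnk^{-\kappa-1}.
\end{equation}
If $H$ has a vertex of degree one, then $t(H)=0$. Otherwise $\kappa\ge0$, and
at most $2\kappa$ vertices have degree above two. Summing first over the
vertices of degree two gives $|t(H)|\le n^{2\kappa+1}\varepsilon^m$. The
geometric mean of this bound and~\eqref{eq:tree}, with weights $1/400$ and
$399/400$, shows that
\[
|t(H)|\le2^mnN^{-\kappa}\varepsilon^{m/400}.
\]
If $c(\pi)$ is the number of cycles of $\pi$, then
$\sum_\pi m^{c(\pi)}=m(m+1)\cdots(2m-1)\le(2m)^m$. So at most
$(2m)^{2m}m^{\kappa-m}\le12^mm!\,m^\kappa$ pairs $(\pi,\tau)$ have excess
$\kappa$. Hence $|\ell_m|\le mn(24\varepsilon^{1/400})^m$ for $m\le N$, and
there is an absolute constant $m_0\ge4$ such that
\begin{equation}\label{eq:middle}
\sum_{m_0<m\le N}|\ell_m|\,20^m\le n^{-10}.
\end{equation}
For $3\le m\le m_0$, use~\eqref{eq:tree} when $\kappa\ge1$, and
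$t(H)=\tr(XX\tp)^{m/2}$ when $H$ is a cycle. This gives
\begin{equation}\label{eq:low}
\ell_m=O(n/k^2+\varepsilon^2\rho)=o(N)\qquad(3\le m\le m_0).
\end{equation}
Finally, $\ell_1=0$ and $\ell_2=\rho/2$.

\subsection{Truncation}

\begin{lemma}\label{lem:growth}
For complex $|z|\le20$, we have $|p(z)e^{-\rho z^2/2}|\le e^{o(N)}$.
\end{lemma}

\begin{proof}
Let $\beta_a$ be the eigenvalues of $\cX$, with real orthonormal eigenvectors
$e_a$, and let $g$ be a standard Gaussian vector in $\mathbb R^{2n}$. The
vector $x=\sum_a(z\beta_a)^{1/2}g_ae_a$ satisfies $\Ex xx\tp=z\cX$ and
$\sum_vx_v=0$. Wick's formula gives $p(z)=\Ex\prod_v(1+x_v)$. With
$f(w)=(1+w)e^{-w+w^2/2}$, the product equals
$\exp(-z\sum_a\beta_ag_a^2/2)\prod_vf(x_v)$. Absorbing the first factor into
the Gaussian density, we get
\begin{equation}\label{eq:gauss}
p(z)=\det(I+z\cX)^{-1/2}\,\Ex\prod_vf(\xi_v),\qquad
\xi=\sum_a\Bigl(\frac{z\beta_a}{1+z\beta_a}\Bigr)^{1/2}g_ae_a .
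\end{equation}
For $z>0$ this is a change of variables. It extends to $|z|\le20$ by
analyticity in $\sqrt z$, because $\log|f(w)|\le O(|w|^2)$ and the map
$g\mapsto\xi$ has norm $O(\sqrt\varepsilon)$. The determinant factor is
$\exp(\rho z^2/2+O(\varepsilon^2\rho))$.

Since $\cX_{vv}=0$ and $(\cX^2)_{vv}\le1/k$, we have
$\Ex|\xi_v|^2=O(k^{-1/2})$ and $\Ex\xi_v^2=O(1/k)$. Near zero,
$\log f(w)=w^3/3-w^4/4+O(|w|^5)$. So, for a large absolute constant $c$ and
all $w\in\mathbb C$,
\[
\log|f(w)|\le h(w):=\frac{\operatorname{Re}(w^3/3-w^4/4)}{1+|w|^2}
+\frac{c|w|^5}{1+|w|^3}.
\]
On all of $\mathbb C$, we have $h(w)=\operatorname{Re}(w^3/3-w^4/4)+O(|w|^5)$
and $|\nabla h(w)|=O(r(w))$, where $r(w)=\min(|w|,|w|^2)$. Put
$H(g)=\sum_vh(\xi_v)$. As $\Ex\xi_v^3=0$ and $\Ex\xi_v^4=3(\Ex\xi_v^2)^2$,
\[
\Ex H=O(nk^{-5/4}),\qquad |\nabla H|^2=O(\varepsilon Y^2),
\qquad\text{where }\ Y=\Bigl(\sum_vr(\xi_v)^2\Bigr)^{1/2}.
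\]
The function $Y$ of $g$ is $O(\sqrt\varepsilon)$-Lipschitz, and
$\Ex Y^2\le\sum_v\Ex|\xi_v|^4=O(n/k)$. Apply~\eqref{eq:pisier}, the bound
$Y^2\le2(\Ex Y)^2+2(Y-\Ex Y)^2$, and Gaussian concentration. They give
\[
\log\Ex e^H\le O(nk^{-5/4}+\varepsilon n/k+1).
\]
This is $o(N)$, since $n/k\le k\log^4n$.
\end{proof}

\begin{lemma}\label{lem:truncate}
Let $\mathcal W$ be the event $|\zeta-1|\le n^{-1/5}$. Then
\[
L(A)=\log\Ex\Bigl[1_{\mathcal W}
\exp\Bigl(\sum_{m=2}^{m_0}\ell_m\zeta^m\Bigr)\Bigr]+O(n^{-10}).
\]
\end{lemma}

\begin{proof}
The entire functions $p(z)e^{-\rho z^2/2}$ and $\exp(\sum_{m=3}^N\ell_mz^m)$
have the same Taylor coefficients through degree $N$. On $|z|\le20$, the first
has modulus at most $e^{o(N)}$ by Lemma~\ref{lem:growth}. The second has
modulus $e^{o(N)}$ by~\eqref{eq:middle} and~\eqref{eq:low}. By Schwarz's lemma,
their ratio is $1+O(10^{-N}e^{o(N)})$ on $|z|\le2$. Using~\eqref{eq:middle}
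again, we obtain
\[
p(z)=\bigl(1+O(n^{-10})\bigr)\exp\Bigl(\sum_{m=2}^{m_0}\ell_mz^m\Bigr)
\qquad(|z|\le2).
\]
The exponent is $O(n/k)=o(n^{3/5})$, whereas $\mathcal W$ fails with
probability $e^{-\Omega(n^{3/5})}$. So the values $\zeta\le2$ outside
$\mathcal W$ are negligible in~\eqref{eq:gamma}. Lemma~\ref{lem:growth} and
Cauchy's estimate give $|\sigma_j(X)|\le20^{-j}e^{o(n)}$, whence
$|p(\zeta)|\le e^{o(n)}(1+(\zeta/20)^n)$. The event $\zeta>2$ has probability
$e^{-\Omega(n)}$, and $\Ex\zeta^n\le e^n$. That event therefore contributes
$e^{-\Omega(n)}$, which is also negligible.
\end{proof}

\subsection{The first coefficients}

Every entry $x$ of $X$ equals $1/k-1/n$ or $-1/n$. Therefore
\begin{equation}\label{eq:twovalues}
x^2=\alpha x+\alpha',\qquad \alpha=\frac{\rho-1}n,\quad \alpha'=\frac\rho{n^2},
\qquad |\alpha|\le\frac1k,\quad 0\le\alpha'\le\frac1{kn}.
\end{equation}

\begin{proof}[Proof of~\eqref{eq:local}]
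Only permutations without fixed points contribute to~\eqref{eq:ell}. Listing
them for $m=3$ and $m=4$ gives
\begin{align*}
\ell_3&=\frac23\sum_{i,j}x_{ij}^3=\frac{2\rho(\rho-1)}{3n},\\
\ell_4&=\frac14\tr(XX\tp)^2-\frac{3\rho^2}{2n}+\frac32\sum_{i,j}x_{ij}^4
=\frac\Delta4-\frac{5\rho^2}{4n}+O(n/k^3).
\end{align*}
Let $5\le m\le m_0$. A cycle has $t(H)=O(\|X\|^2(\Delta+n/k^2))$, and a graph
of excess at least two has $t(H)=O(n/k^3)$. A graph of excess one and minimum
degree at least two consists either of two cycles joined by a path, possibly
of length zero, or of three paths with common ends. Use the bounds
\[
|(\cX^j)_{vw}|\le\|X\|^{j-2}/k\quad(j\ge2),\qquad
\|\cX^j\|_F\le\|X\|^{j-1}\sqrt{2n/k}\quad(j\ge1).
\]
In the first case, apply the entry bound to both cycles and the operator norm
to the joining path. In the second, apply the entry bound to a longest path
and the Frobenius bound to the other two. In both cases,
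$t(H)=O(\|X\|^{m-4}n/k^2)$. Thus, on $\mathcal W$, the sum
$\sum_{m=3}^{m_0}\ell_m\zeta^m$ equals $\ell_3+\ell_4$ up to the error allowed
in~\eqref{eq:local}.

It remains to integrate $e^{\rho\zeta^2/2}$. With $x=1/\zeta$ and
$a=\rho/n\le1/k$, the integrand is a constant multiple of $e^{nf_a(x)}$, where
$f_a(x)=\log x-x+a/(2x^2)$. Near $1$, this function has its maximum at
$1-a+O(a^2)$. Its value there is $-1+a/2+a^2/2+O(a^3)$, and its second
derivative is $-1+a+O(a^2)$. Apply Laplace's method with its first correction
term, which is smooth in $a$, and divide by the same expansion at $a=0$. This
gives
\[
\log\Ex\bigl[1_{\mathcal W}\,e^{\rho\zeta^2/2}\bigr]
=\frac\rho2+\frac{\rho^2+\rho}{2n}+O(na^3+a^2+a/n+n^{-2}).
\]
The error is $O(n/k^3)$. Adding $\ell_3+\ell_4$ gives
$\Phi(n,k)+\Delta/4+O(n/k^3)$, and Lemma~\ref{lem:truncate} finishes the proof.
\end{proof}

\section{The comparison and final proofs}

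\subsection{Comparison with a design}

The error in~\eqref{eq:local} can exceed $\Delta$ when $A$ is nearly a design,
so we compare the two expansions term by term. If $k\in\{1,n-1,n\}$, every
member of $\Lambda_n^k$ is a design. Assume therefore that $2\le k\le n-2$ and
that $D\in\Lambda_n^k$ is a design. Then $\lambda$ is a positive integer, so
$k\ge\sqrt n$. The complementary design gives $n-k\ge\sqrt n$. Hence
$k-\lambda=k(n-k)/(n-1)\ge\sqrt n/2$.

\begin{lemma}\label{lem:integer}
If $A\in\Lambda_n^k$ is not a design, then $k^4\Delta\ge\sqrt{k-\lambda}$.
\end{lemma}

\begin{proof}
The integer matrices $k^2E$ and $k^2E'$ each have at most $h=k^4\Delta$ nonzero
rows. Since $E$ is nonzero and has trace zero, it has a unit eigenvector
$\xi\perp\one$ with eigenvalue $\mu>0$. By~\eqref{eq:E}, the vector
$A\tp\xi=kX\tp\xi$ is an eigenvector of $E'$ with the same eigenvalue, and its
squared length is $k^2(s+\mu)>k-\lambda$. Both eigenvectors have at most $h$
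nonzero coordinates. A zero--one matrix with at most $h$ rows and $h$ columns
has operator norm at most $h$, so $h^2>k-\lambda$.
\end{proof}

Suppose now that $\|X\|\le\varepsilon$. The centered matrix of $D$ has norm
$\sqrt s\le\varepsilon$ as well. Write $t_A$ and $t_D$ for the graph sums of
the two matrices, and put
\[
\cE=k^{-4}+k^{-2}\sqrt\Delta+\varepsilon\Delta .
\]

\begin{lemma}\label{lem:compare}
For each fixed connected bipartite multigraph $H$ other than the $4$-cycle,
$t_A(H)-t_D(H)=O(\cE)$. For the $4$-cycle, the difference is $\Delta$.
\end{lemma}

\begin{proof}
We also allow \emph{marked} edges, including loops. A marked edge joins two row
vertices or two column vertices, and contributes an entry of $E$ or $E'$
respectively. These matrices have norm at most $\varepsilon$ and vanish for
$D$, and~\eqref{eq:tree} still holds. Call $H$ \emph{exceptional} if it is a
cycle whose length is four when marked edges are counted twice. For such $H$,
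the difference is $\Delta$, by~\eqref{eq:E} and~\eqref{eq:trace}. We prove the
bound $O(\cE)$ for every other connected $H$, by induction on the number of
edges.

A graph without edges has $t(H)=n$. A graph with a loop or a vertex of degree
one has $t(H)=0$. If two unmarked edges are parallel,
apply~\eqref{eq:twovalues} to them. If a vertex of degree two has unmarked
edges to two distinct neighbours, sum over it using~\eqref{eq:E}. These
operations give, respectively,
\[
t(H)=\alpha\,t(H_1)+\alpha'\,t(H_2),\qquad
t(H)=s\,t(H_1)-\frac sn\,t(H_2)+t(H_3).
\]
All the new graphs have fewer edges. The graphs $H_1,H_3$ are connected, and
$H_3$, in which a marked edge replaces the path of length two, is not
exceptional. The graph $H_2$ has at most two components, each with $t=O(n)$.
By induction, the difference for $H$ is $O((\cE+\Delta)/k+\cE)=O(\cE)$.

We are left with \emph{reduced} graphs. These have no loops and no parallel
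unmarked edges, all degrees are at least two, and a vertex that meets no marked
edge has degree at least three. We show directly that $t_A(H)=O(\cE)$ for
every reduced $H$ that is not exceptional. The same argument applies to $D$.
Recall that $n\le k^2$.

\emph{Case 1: no marked edge.} If $\kappa\ge5$, then~\eqref{eq:tree} gives
$O(k^{-4})$. If the sides have sizes $a\le b$, then $a\ge3$ and
$\kappa\ge2b-a$. So the only graphs with $\kappa\le4$ are $K_{3,3}$ and the
cube. Put $Y=X+2J$ and $U=YY\tp$. Then
\[
|x_{ic}|\le y_{ic}\le2/k,\qquad U_{ij}\le1_{i=j}/k+|E_{ij}|+4/n .
\]

For $K_{3,3}$ we have $t=\sum\tau_{ijl}^3$, where
$\tau_{ijl}=\sum_cx_{ic}x_{jc}x_{lc}$. By~\eqref{eq:E}, the absolute cubes of
the entries of $XX\tp$, or of $X\tp X$, have sum $O(n/k^3+\Delta/k)$. The same
bound holds for $\sum\tau_{ijl}^2=\sum_{c,c'}((X\tp X)_{cc'})^3$. Since
$\tau_{iil}=\alpha(XX\tp)_{il}$, the terms with $i=j$ contribute $O(\cE)$. For
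$i\ne j$, use $|\tau_{ijl}|\le U_{ij}/k$ and
$\sum_l\tau_{ijl}^2\le\sum_cx_{ic}^2x_{jc}^2\le U_{ij}/k^2$. These terms
contribute at most
\[
\frac4{kn}\sum_{i,j,l}\tau_{ijl}^2
+\frac1{k^3}\sum_{i\ne j}|E_{ij}|\Bigl(|E_{ij}|+\frac4n\Bigr)
=O\Bigl(k^{-4}+\frac\Delta k+\frac{\sqrt\Delta}{k^3}\Bigr)=O(\cE).
\]

For the cube, put $S_{ijl}=\sum_cy_{ic}y_{jc}y_{lc}$, so that
$S_{ijl}\le2U_{ij}/k$ and $\sum_lS_{ijl}=2U_{ij}$. By the
arithmetic--geometric mean inequality and symmetry,
\[
|t|\le\sum S_{ijl}S_{ijm}S_{ilm}S_{jlm}
\le\frac8{k^2}\sum S_{ijl}U_{ij}U_{il}U_{jl}
\le\frac{16}{k^2}\sum U_{ij}^4 .
\]
The last sum is $O(n/k^4+\Delta/k^2+n^{-2})$, so $t=O(\cE)$.

\emph{Case 2: no bridge, and exactly one marked edge.} Let $a$ be the size of
the side containing that edge, and $b$ the size of the other side. The degree
conditions give $a\ge3$ and then $b\ge3$. They also show that the number
$a+b+\kappa-1$ of unmarked edges is at least $\max(3b,3a-4)$. If $\kappa\le2$,
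then $2b\le a+1$ and $2a\le b+5$, which contradicts $b\ge3$. So $\kappa\ge3$.
Delete the marked edge, and glue two copies of the remainder at its two ends.
The resulting graph $H^*$ is connected and has excess $2\kappa$. By
Cauchy--Schwarz and~\eqref{eq:tree},
\[
|t(H)|\le\sqrt{\Delta\,t(H^*)}=O(k^{-2}\sqrt\Delta).
\]

\emph{Case 3: no bridge, and at least two marked edges.} If $H$ is a cycle,
then it has a third edge, and $|t(H)|\le\varepsilon\Delta$. Otherwise
$\kappa\ge1$. Bound the product of the entries on two marked edges by the mean
of their squares. In each of the two resulting sums, one of these edges has
disappeared and the graph is still connected. Summing along a spanning tree
through the squared edge gives $O(\Delta k^{-\kappa})=O(\cE)$.

\emph{Case 4: $H$ has a bridge.} Take two leaves of the tree of
$2$-edge-connected components, and root each at the end of its bridge. Let
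$f_1,f_2\in\mathbb R^n$ be their graph sums with the image of the root fixed.
The rest of $H$ is connected, so it defines a matrix with bounded absolute line
sums. Hence $|t(H)|=O(|f_1|\,|f_2|)$. Now $|f_i|^2$ is the graph sum of two
copies of the $i$th leaf glued at the root. That graph is reduced, has no
bridge, and is not a cycle. Cases 1--3 give $|f_i|^2=O(\cE)$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:relative}]
By Lemma~\ref{lem:integer}, $k^4\Delta\to\infty$. Thus $\cE$ and $n^{-10}$ are
both $o(\Delta)$. By Lemma~\ref{lem:compare}, the exponents in
Lemma~\ref{lem:truncate} for $A$ and $D$ differ by $\Delta\zeta^4/4+O(\cE)$.
This is $(1/4+o(1))\Delta$, uniformly on $\mathcal W$. Both integrands are
positive there, so~\eqref{eq:relative} follows.
\end{proof}

\subsection{Completion of the proofs}

If $k\ge\sqrt n/\log^2n$ and $\|X\|>\varepsilon$, then
$\Delta\ge(\varepsilon^2-s)^2\ge n^{-1/25}/2$. The error in~\eqref{eq:global}
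is then $o(\Delta)$, so
\begin{equation}\label{eq:far}
L(A)\ge\Phi(n,k)+\bigl(\tfrac14-o(1)\bigr)\Delta
\qquad(\|X\|>\varepsilon).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ryser}]
As in Section~5.1, $k\ge\sqrt n$. If $\|X\|\le\varepsilon$,
apply~\eqref{eq:relative}. Otherwise use~\eqref{eq:far}. The centered matrix of
$D$ has norm at most $n^{-1/4}$, so~\eqref{eq:local} gives
$L(D)=\Phi(n,k)+O(n^{-1/5})$, and $n^{-1/5}=o(\Delta)$ in this case. Either
way, $L(A)-L(D)\ge(1/4-o(1))\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minc}]
We first show that, for $k\ge\sqrt n/\log^2n$,
\begin{equation}\label{eq:window}
-o(n/k^2)\le\log\frac{P(n,k)}{\gamma_n}-\Phi(n,k)
\le\Bigl(\frac38+o(1)\Bigr)\frac n{k^2}.
\end{equation}
The lower bound follows from~\eqref{eq:local} and~\eqref{eq:far}. For the upper
bound, let $A$ be the circulant matrix of a uniformly random $k$-subset $S$ of
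$\mathbb Z/n\mathbb Z$. For $d\ne0$, the variable $N_d=|S\cap(S+d)|$ has mean
$\lambda$, and $k^4\Delta=n\sum_{d\ne0}(N_d-\lambda)^2$. If $2d\ne0$, then
$N_d$ counts the edges that $S$ induces in a $2$-regular graph, and
\[
\operatorname{Var}N_d
=\lambda\Bigl(1+\frac{(k-1)(k-2)}{n-2}-\lambda\Bigr)\le\lambda .
\]
If $2d=0$, then $N_d$ is twice a sum of pairwise nonpositively correlated
indicators, so its variance is at most $2\lambda$. Hence
$\Ex\Delta\le n^2\lambda/k^4\le n/k^2$, and $\Delta\le3n/(2k^2)$ with
probability at least $1/3$. The nonzero singular values of $X$ have the form
$k^{-1}|\sum_{a\in S}\chi(a)|$, with $\chi$ a nontrivial character. By
Hoeffding's inequality for sampling without replacement~\cite{hoeffding},
$\|X\|\le k^{-1/2}\log n\le\varepsilon$ with probability $1-o(1)$. Some $S$ has
both properties, and~\eqref{eq:local} gives the upper bound
in~\eqref{eq:window}.

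We now prove $P(n,k+1)<P(n,k)$ in three ranges. If $k\ge\sqrt n/\log^2n$, it
follows from~\eqref{eq:window}, because
$\Phi(n,k)-\Phi(n,k+1)=(1/2+o(1))n/k^2$.

Next let $k_0\le k<\sqrt n/\log^2n$, where $k_0$ is a large absolute constant.
Put $K=k+1$ and $b=\lceil K^2\log^2K\rceil\le n$, and write $n$ as a sum of
integers $n_i\in[b,2b)$. Each pair $(n_i,K)$ lies in the range
of~\eqref{eq:window}, and $\log\gamma_{n_i}=-n_i+o(n_i/K^2)$ as $K\to\infty$. A
direct sum of minimizers therefore gives, for large $k_0$,
\[
\frac{\log P(n,K)}n\le-1+\frac1{2K}+\frac{3/8-1/12+o(1)}{K^2}
<-1+\frac1{2k}\le\log g_k .
\]
By~\eqref{eq:schrijver}, $P(n,K)<P(n,k)$.

Finally, there are only finitely many $k<k_0$. For each of them, $g_{k+1}<g_k$,
so the limit in~\eqref{eq:schrijver} gives $P(n,k+1)<P(n,k)$ once $n$ is large.
\end{proof}

\end{document}
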